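\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,amsfonts}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Ham}{\operatorname{Ham}}
\newcommand{\Symp}{\operatorname{Symp}}
\newcommand{\Cal}{\operatorname{Cal}}
\newcommand{\Int}{\operatorname{int}}
\newcommand{\id}{\mathrm{id}}

\begin{document}

\title{Stable Calabi quasi-morphisms and Py's quasi-states on surfaces of positive genus}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
On every closed oriented surface of positive genus we construct a Calabi quasi-morphism which induces Py's quasi-state and is monotone on all time-dependent Hamiltonians. In particular, it is Lipschitz in Hofer's metric. In genus at least two its defect is the least possible.
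\end{abstract}

\section{Introduction}\label{sec:intro}

In \cite{R} M. Rosenberg proves that P. Py's Calabi quasi-morphism on a surface of higher genus gives a quasi-state. The heart of his theorem is a monotonicity property for autonomous Hamiltonians. On the sphere, the quasi-morphism of M. Entov and L. Polterovich \cite{EP1,EP2} has this property for time-dependent Hamiltonians as well, and this is what ties it to Hofer's geometry. Here we extend Rosenberg's theorem to time-dependent Hamiltonians, by constructing a new quasi-morphism which agrees with Py's on all autonomous flows. The main tool is an inequality of C. Taubes for symplectic four-manifolds. We also treat the torus, by a different method.

\subsection{Hamiltonian Diffeomorphisms}

Let $M$ be a closed connected surface of genus $g\ge1$ with an area form $\omega$. We normalize its total area $A$ by
\[ A=2g-2\quad\text{if } g\ge2,\qquad A=1\quad\text{if } g=1 .\]
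A \textbf{Hamiltonian} is a smooth function $H_t(x)$ on $[0,1]\times M$. Its flow $\phi_H^t$ integrates the vector field $X_t$ with $i_{X_t}\omega=-dH_t$. The maps $\phi_H=\phi_H^1$ form the group $\Ham(M)$, a normal subgroup of the group $\Symp(M)$ of all diffeomorphisms preserving $\omega$. We write
\[ I(H)=\int_0^1\!\!\int_M H_t\,\omega\,dt,\qquad [f,\gamma]=f^{-1}\gamma^{-1}f\gamma .\]
The flow $\phi_H^t\phi_K^t$ is generated by $(H\#K)_t=H_t+K_t\circ(\phi_H^t)^{-1}$, and $I(H\#K)=I(H)+I(K)$. For Hamiltonians with compact support in an open set $U\ne M$, the number $I(H)$ depends only on $\phi_H$. It is the \textbf{Calabi invariant} $\Cal_U(\phi_H)$. We refer to \cite{MS,P} for these facts, and for the flux homomorphism and Hofer's metric.

\subsection{Stable Quasi-morphisms}

All quasi-morphisms below are homogeneous unless stated otherwise. Thus a \textbf{quasi-morphism} is a map $\nu:\Ham(M)\to\R$ with $\nu(\phi^n)=n\nu(\phi)$ for $n\in\Z$, whose \textbf{defect}
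\[ D(\nu)=\sup_{\phi,\psi}|\nu(\phi\psi)-\nu(\phi)-\nu(\psi)| \]
is finite. It is invariant under conjugation and additive on commuting elements.

\begin{defn}
For a quasi-morphism $\nu$ and a Hamiltonian $H$ put
\[ \zeta_\nu(H)=\frac{I(H)-\nu(\phi_H)}{A}. \]
We call $\nu$ \textbf{stable} if $H\le K$ implies $\zeta_\nu(H)\le\zeta_\nu(K)$ for all time-dependent $H$ and $K$. We say that $\nu$ is \textbf{Calabi on annuli} if $\nu(\phi_H)=I(H)$ whenever $H$ is supported in a compact embedded annulus. The term \textbf{Calabi on discs} is defined likewise.
\end{defn}

A stable quasi-morphism is Lipschitz in Hofer's metric (Lemma \ref{lem:basic}). Such quasi-morphisms are usually obtained from a field summand of quantum homology, which a surface of positive genus does not have; see \cite{E2}. On the sphere there are further examples coming from Lagrangian links \cite{C1,PS}, but C.~Y. Mak and I. Trifa \cite{MT} showed that link spectral invariants in positive genus are not quasi-morphisms.

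Many quasi-morphisms are known in positive genus, including Calabi ones \cite{Py1,Py2,Br}, which are built by averaging topological invariants of trajectories. M. Khanevsky \cite{Kh} showed that broad families of such averages are not continuous in Hofer's metric, and noted that the only Hofer-Lipschitz examples on surfaces known to him were in genus zero. To our knowledge, no nonzero Hofer-Lipschitz quasi-morphism was previously known on a closed surface of positive genus.

\subsection{Py's Quasi-states}

A \textbf{quasi-state} is a monotone functional $\xi:C(M)\to\R$ with $\xi(1)=1$ which is linear on each closed unital subalgebra generated by one function. It is Lipschitz in the uniform norm. Hence it is determined by its values on \textbf{generic Morse functions}, that is, Morse functions with distinct critical values.

Let $g\ge2$. Py \cite{Py1} constructed a quasi-morphism $\mu_{\rm Py}$ which is Calabi on discs and annuli, and showed that $\xi=\zeta_{\mu_{\rm Py}}|_{C^\infty(M)}$ is given on a generic Morse function by
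\begin{equation}\label{eq:py}
\xi(F)=\frac1{2g-2}\sum_{i=1}^{2g-2}F(x_i).
\end{equation}
Here the $x_i$ are the \textbf{essential critical points}. They correspond to the vertices of the Reeb graph of $F$ which remain trivalent after all hanging trees are removed. Rosenberg \cite{R} proved that $\xi$ extends to a quasi-state. F. Zapolsky \cite{Z1} later placed it in a large family of isotopy-invariant quasi-states, described by additive functions on subsurfaces.

Let $g=1$. The Reeb graph of a generic Morse function $F$ is then a circle with trees attached. Let $\widehat F$ be equal to $F$ over the circle, and over each tree to the value of $F$ at its root. The formula
\begin{equation}\label{eq:pytorus}
\xi(F)=\int_M\widehat F\,\omega
\end{equation}
arises from Py's quasi-morphism on the torus \cite{Py2}. Zapolsky \cite{Z2} showed that it defines a quasi-state, found earlier in another form by D. Grubb. In both cases we call $\xi$ \textbf{Py's quasi-state}.

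\medskip
\textbf{Main Result.} In every positive genus, $\xi$ comes from a stable quasi-morphism.

\begin{thm}\label{thm:main}
For every $g\ge1$ there is a stable quasi-morphism $\mu$ on $\Ham(M)$ which is Calabi on discs and satisfies $\zeta_\mu(F)=\xi(F)$ for all $F\in C^\infty(M)$.

If $g\ge2$, then $\mu$ is also Calabi on annuli, is invariant under conjugation by $\Symp(M)$, and has defect exactly $2g-2$. No stable quasi-morphism inducing $\xi$ has a smaller defect.
\end{thm}

Thus, for $g\ge2$, we have $\mu=\mu_{\rm Py}$ on every autonomous diffeomorphism, while $\zeta_\mu$ is monotone on all Hamiltonians. Two complements appear in Section \ref{sec:steps}: minimality of the defect characterizes Py's quasi-state, and the torus carries a continuum of linearly independent stable quasi-morphisms.

We do not assert that Py's own quasi-morphisms are stable. Our $\mu$ is obtained from the Hahn--Banach theorem if $g\ge2$, and from an ultrafilter limit if $g=1$. We do not determine the least defect on the torus.

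\medskip
\textbf{Organization of the work.} Section \ref{sec:steps} reduces the main theorem to three statements, and Section \ref{sec:stab} collects general facts on stability. The quasi-morphism in higher genus is constructed in Sections \ref{sec:canonical}, \ref{sec:duality} and \ref{sec:annuli}. In Section \ref{sec:pants} we bound its defect from below and identify its quasi-state. Section \ref{sec:torus}, on the torus, depends only on Section \ref{sec:stab}.

\section{Main Steps}\label{sec:steps}

The proof rests on the following three theorems.

\begin{thm}\label{thm:exist}
Let $g\ge2$. There is a stable $\Symp(M)$-invariant quasi-morphism on $\Ham(M)$ which is Calabi on discs and annuli and has defect at most $2g-2$.
\end{thm}

\begin{thm}\label{thm:rigid}
Let $g\ge2$, and let $\nu$ be a stable quasi-morphism which is Calabi on annuli. Then $D(\nu)\ge2g-2$. If equality holds, then $\zeta_\nu=\xi$ on $C^\infty(M)$.
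\end{thm}

\begin{thm}\label{thm:torus}
Let $g=1$. There are linearly independent stable quasi-morphisms $\mu_b$, $0<b\le1$, such that $\mu_1$ is Calabi on discs and $\zeta_{\mu_1}=\xi$ on $C^\infty(M)$.
\end{thm}

\begin{proof}[Proof of Theorem \ref{thm:main}]
For $g=1$ take $\mu=\mu_1$. For $g\ge2$ take $\mu$ from Theorem \ref{thm:exist}. By Theorem \ref{thm:rigid}, its defect is $2g-2$ and it induces $\xi$. In particular, $\xi$ vanishes on functions supported in annuli. By Lemma \ref{lem:basic}(iii) below, every stable quasi-morphism inducing $\xi$ is therefore Calabi on annuli. Its defect is at least $2g-2$ by Theorem \ref{thm:rigid}.
\end{proof}

\section{Stability}\label{sec:stab}

In this section we show that stability follows from a one-sided estimate with a bounded error, and we record its standard consequences.

\begin{lem}\label{lem:criterion}
Let $\nu$ be a quasi-morphism. Suppose there is a constant $C$ such that $\nu(\phi_H)\le I(H)+C$ for all $H\ge0$. Then $\nu$ is stable.
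\end{lem}

\begin{proof}
Let $H\le K$. Then $K=H\#L$, where $L_t=(K_t-H_t)\circ\phi_H^t\ge0$ and $I(L)=I(K)-I(H)$. Hence $\phi_K^n=\phi_H^n\psi_n$, where $\psi_n$ is a product of $n$ conjugates of $\phi_L$. The map $\psi_n$ is generated by a nonnegative Hamiltonian with integral $nI(L)$, so
\[ n\nu(\phi_K)\le n\nu(\phi_H)+nI(L)+C+D(\nu). \]
Divide by $n$ and let $n\to\infty$.
\end{proof}

\begin{lem}\label{lem:basic}
Let $\nu$ be stable.
\begin{enumerate}
\item[(i)] For all Hamiltonians $H$ and $K$,
\[ \int_0^1\min_M(K_t-H_t)\,dt\le\zeta_\nu(K)-\zeta_\nu(H)\le\int_0^1\max_M(K_t-H_t)\,dt. \]
Consequently $\nu$ is $A$-Lipschitz in Hofer's metric.
\item[(ii)] On $C^\infty(M)$ the functional $\zeta_\nu$ is $\Ham(M)$-invariant, and it is linear on any space of Poisson commuting functions.
\item[(iii)] Suppose that $F\in C^\infty(M)$ is nonnegative, is at least $1$ on the support of every $H_t$, and satisfies $\zeta_\nu(F)=0$. Then $\nu(\phi_H)=I(H)$.
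\end{enumerate}
\end{lem}

\begin{proof}
For a smooth function $a(t)$ we have $\zeta_\nu(H+a)=\zeta_\nu(H)+\int_0^1a\,dt$. Comparing $K$ with such Hamiltonians $H+a$ gives the inequalities in (i). The number $(I(K)-I(H))/A$ lies in the same interval, which gives the Lipschitz bound. In (ii), invariance and additivity follow from the same properties of $\nu$, and real homogeneity follows from additivity and (i). In (iii) we have $-CF\le H\le CF$ for some $C$, so $\zeta_\nu(H)=0$.
\end{proof}

\section{The Canonical Class}\label{sec:canonical}

From here to the end of Section \ref{sec:pants} we assume $g\ge2$, so $A=2g-2$. In this section we turn a relation between commutators and a nonnegative Hamiltonian into a closed symplectic four-manifold, and apply the following theorem of Taubes \cite{T}.

\begin{thm}\label{thm:taubes}
Let $(E,\Omega)$ be a closed symplectic four-manifold with $b_2^+(E)>1$. Then $-c_1(E,\Omega)\cdot[\Omega]\ge0$.
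\end{thm}

Hamiltonian fibrations were used to study Hofer's norm and commutator length by Polterovich \cite{P} and Entov \cite{E1}. H. Endo and D. Kotschick \cite{EK} applied Seiberg--Witten theory to commutator length in mapping class groups. For flat bundles, the number $\kappa$ below is one of the characteristic numbers studied by Kotschick and S. Morita \cite{KM}.

\begin{defn}
A pair $(\phi,a)\in\Ham(M)\times\R$ is \textbf{elementary} if $\phi=[f,\gamma]$ and one of the following holds.
\begin{enumerate}
\item[(I)] $f\in\Ham(M)$, $\gamma\in\Symp(M)$ and $a=0$.
\item[(II)] $f$ and $\gamma$ are time-one maps of symplectic isotopies which are the identity near a point $p\in M$, and $a=\Cal_{M\setminus\{p\}}(\phi)$.
\end{enumerate}
\end{defn}

In case (II), a Hamiltonian for $\phi$ supported in $M\setminus\{p\}$ is exhibited in the proof of Lemma \ref{lem:block}. Since $[f,\gamma]^{-1}=[\gamma^{-1}f\gamma,\gamma^{-1}]$, the pair $(\phi^{-1},-a)$ is elementary whenever $(\phi,a)$ is.

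Let $\pi:E\to S$ be an oriented $M$-bundle over a closed oriented surface, and let $\Omega$ be a closed $2$-form which is positive on the fibers. The $\Omega$-orthogonal complement of the vertical bundle $V$ is a connection with symplectic holonomy. We say that $\Omega$ is \textbf{flat} over an open set of $S$ if $\Omega^2=0$ there. The horizontal distribution is then the kernel of $\Omega$, so it is integrable, and in suitable local trivializations $\Omega$ is pulled back from the fiber. Put
\[ \kappa(\Omega)=-\langle e(V)\smile[\Omega],[E]\rangle,\qquad \operatorname{vol}(\Omega)=\frac12\int_E\Omega^2 . \]
The $(t,s)$-plane is always oriented by $dt\wedge ds$.

\begin{lem}\label{lem:block}
Let $(\phi,a)$ be elementary. There are an $M$-bundle over the torus, a closed $2$-form $\Omega$ restricting to $\omega$ on the fibers, and a disc $B$ in the torus with the following properties. The form $\Omega$ is flat outside a compact subset of $\Int B$, its clockwise holonomy around $\partial B$ is $\phi$, and
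\[ \operatorname{vol}(\Omega)=a,\qquad \kappa(\Omega)=0. \]
\end{lem}

\begin{proof}
Write $\phi=[f,\gamma]$. Let $f_t$ be an isotopy from the identity to $f$, stationary near $t=0,1$, and generated by vector fields $X_t$ with $i_{X_t}\omega=-\alpha_t$. We choose functions $F_t$ with
\[ dF_t=\gamma^*\alpha_t-\alpha_t \]
as follows. In case (I), take $\alpha_t=dG_t$ and $F_t=G_t\circ\gamma-G_t$. In case (II), take $\alpha_t$ vanishing near $p$. Then $\gamma^*\alpha_t-\alpha_t$ is exact because $\gamma$ is isotopic to the identity, and we let $F_t$ be the primitive vanishing near $p$. The path $[f_t,\gamma]$ is generated by $F_t\circ f_t$, so $I(F)=a$ in both cases.

Let $Y=[0,1]_s\times M/(1,x)\sim(0,\gamma x)$ be the mapping torus. Let $\rho(s)$ be nondecreasing, equal to $0$ near $0$ and to $1$ near $1$. The forms $\omega$ and $\beta_t=\alpha_t+d(\rho F_t)$ descend to closed forms on $Y$. On $E=(\R/\Z)_t\times Y$ put
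\[ \Omega=\omega+dt\wedge\beta_t . \]
This form is closed, and
\begin{equation}\label{eq:curv}
\tfrac12\Omega^2=\rho'(s)F_t\;\omega\wedge dt\wedge ds .
\end{equation}
Hence $\operatorname{vol}(\Omega)=a$. For small $\delta$, the form $\Omega$ is flat outside a compact subset of the interior of $B=[\delta,1-\delta]^2$.

The horizontal lift of $\partial_s$ is $\partial_s$. That of $\partial_t$ is $\partial_t+X$, where $i_X\omega=-\alpha_t-\rho\,dF_t$. So parallel transport is trivial along the vertical sides of $B$, is $f$ along the bottom, and is $\gamma^{-1}f\gamma$ along the top. The clockwise holonomy at the corner $(\delta,\delta)$ is $[f,\gamma]$.

The classes $e(V)$ and $[\omega]$ come from the three-manifold $Y$, so their product vanishes. To prove $\kappa(\Omega)=0$ it remains to see that $e(V)\smile[\beta_t]=0$ on $Y$. In case (I), $\beta_t$ is the differential of $G_t+\rho F_t$, which is a well-defined function on $Y$. In case (II), the isotopy of $\gamma$ identifies $Y$ with $S^1\times M$. Then $e(V)$ is Poincar\'e dual to a multiple of $S^1\times\{p\}$, and $\beta_t$ vanishes on this circle.
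\end{proof}

\begin{prop}\label{prop:key}
Let $(\phi_1,a_1),\dots,(\phi_k,a_k)$ be elementary. If $H\ge0$ and $\phi_H=\phi_1\cdots\phi_k$, then
\[ a_1+\dots+a_k\le I(H)+2kA. \]
\end{prop}

\begin{proof}
Take the bundles of Lemma \ref{lem:block}, with discs $B_1,\dots,B_k$, and one additional product bundle $T^2\times M$ with the form $\omega$. Attach each of the first $k$ bundles to the last by a fiber sum. In the $j$-th bundle we perform the sum near the corner $(\delta,\delta)$, outside $B_j$, where $\Omega=\omega$, and we glue by the identity of $M$. We obtain a bundle $\pi:E\to S$ over a surface of genus $k+1$, with a closed form $\Omega$. Euler forms can be chosen to be pulled back from $M$ in the gluing regions, so $\kappa$ is additive under this operation. Thus
\[ \operatorname{vol}(\Omega)=\sum_j a_j,\qquad\kappa(\Omega)=0. \]
The manifold $E$ contains the product of a one-holed torus $T_0$ with $M$. The intersection form on $H_1(T_0)\otimes H_1(M)$ is nondegenerate of signature zero, so $b_2^+(E)\ge2g>1$.

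Join a base point in the product part to the corners of the discs $B_j$ by otherwise disjoint arcs, along which $\Omega=\omega$ in the given trivializations. A regular neighborhood $B$ of the arcs and discs is a disc. If the arcs leave the base point in the appropriate order, the clockwise holonomy around $\partial B$ is conjugate to $\phi_1\cdots\phi_k$. The form $\Omega$ is flat outside $B$ and near $\partial B$.

Reparametrize time so that $H_t=0$ near $t=0,1$, and extend $H_t$ by zero and $\rho$ by constants to $\R$. Over a disc $B'\subset\R^2$ containing $[0,1]^2$ in its interior, consider the form
\[ \omega+dt\wedge d(\rho(s)H_t) \]
on $B'\times M$. By the computation in Lemma \ref{lem:block}, it is flat near $\partial B'$, with clockwise holonomy conjugate to $\phi_H$. Its square is nonnegative by \eqref{eq:curv}, and its volume is $I(H)$. Flat symplectic bundles over an annulus with conjugate holonomies are isomorphic. We may therefore replace $\pi^{-1}(B)$ by $B'\times M$. We get a bundle $E'\to S$ with a closed form $\Omega'$ such that $\Omega'^2\ge0$ and $\operatorname{vol}(\Omega')=I(H)$.

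The components of the diffeomorphism group of $M$ are simply connected \cite{EE}. Hence there is a bundle isomorphism $E'\cong E$ which is the identity outside $\pi^{-1}(B)$ and near its boundary. The closed form $\Omega'-\Omega$ then has compact support in $\pi^{-1}(\Int B)\cong\R^2\times M$. Since $H^2_c(\R^2\times M;\R)=\R$, we have
\[ [\Omega']=[\Omega]+\lambda\,\pi^*[\sigma] \]
for some $\lambda$, where $\sigma$ is an area form on $S$ of total area one. Adding $\lambda\pi^*[\sigma]$ raises $\operatorname{vol}$ by $\lambda A$, and raises $\kappa$ by $\lambda(2g-2)=\lambda A$. Therefore
\[ \kappa(\Omega')=I(H)-\sum_j a_j . \]

For every $\epsilon>0$ the form $\Omega_\epsilon=\Omega'+\epsilon\pi^*\sigma$ is symplectic. The vertical and horizontal bundles are orthogonal symplectic subbundles for it, so $c_1(E,\Omega_\epsilon)=e(V)+\pi^*e(TS)$. As $\chi(S)=-2k$, Theorem \ref{thm:taubes} gives
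\[ 0\le\kappa(\Omega')+\epsilon A+2kA. \]
Let $\epsilon\to0$.
\end{proof}

\section{Duality}\label{sec:duality}

We now convert Proposition \ref{prop:key} into a quasi-morphism. The argument is a one-sided version of C. Bavard's duality theorem \cite{Bav}; compare also M. Kawasaki's version for conjugation-invariant norms \cite{Ka}.

\begin{prop}\label{prop:dual}
There is a stable $\Symp(M)$-invariant quasi-morphism $\nu$ with $D(\nu)\le A$ such that $\nu(\phi)\le a+2A$ for every elementary pair $(\phi,a)$.
\end{prop}

\begin{proof}
For $\phi\in\Ham(M)$ define
\[ \ell(\phi)=\inf\Big(I(H)+\sum_{j=1}^k(a_j+2A)\Big), \]
where the infimum is over all factorizations $\phi=\phi_H\phi_1\cdots\phi_k$ with $H\ge0$, $k\ge0$ and $(\phi_j,a_j)$ elementary. Factorizations exist, since a constant can be added to a Hamiltonian. Two factorizations can be multiplied, by moving the second Hamiltonian factor to the left by conjugation. So $\ell(\phi\psi)\le\ell(\phi)+\ell(\psi)$.

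If $\id=\phi_H\phi_1\cdots\phi_k$, then $\phi_H=\phi_k^{-1}\cdots\phi_1^{-1}$, and Proposition \ref{prop:key} gives $-\sum a_j\le I(H)+2kA$. Thus $\ell(\id)=0$, and $\ell(\phi)\ge-\ell(\phi^{-1})$ is finite. Subadditivity also gives
\begin{equation}\label{eq:comm}
|\ell(\phi\,[f,\gamma])-\ell(\phi)|\le2A\qquad(\phi,f\in\Ham(M),\ \gamma\in\Symp(M)).
\end{equation}
Interchanging two adjacent factors in a product multiplies it by one commutator, and hence changes $\ell$ by at most $2A$.

Let $W$ be the rational vector space with a basis $\langle\phi\rangle$ indexed by $\phi\in\Ham(M)$. For $x=\sum_{i=1}^r n_i\langle\psi_i\rangle$ with $n_i\in\Z$, put
\[ N(x)=\lim_{m\to\infty}\frac{\ell(w_m)}m,\qquad w_m=\psi_1^{mn_1}\cdots\psi_r^{mn_r}. \]
We have $\ell(w_{m+m'})\le\ell(w_m)+\ell(w_{m'})+2Ar^2$ and $|\ell(w_m)|=O(m)$, so the limit exists and is finite. It does not depend on the order of the terms, and therefore depends only on $x$. Clearly $N(x+y)\le N(x)+N(y)$, and $N(nx)=nN(x)$ for integers $n\ge0$. So $N$ extends to a sublinear function on $W$. The Hahn--Banach theorem, whose usual proof works over $\Q$, gives a $\Q$-linear map $\Lambda:W\to\R$ with $\Lambda\le N$. Put $\nu(\phi)=\Lambda(\langle\phi\rangle)$.

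The function $N$ vanishes on $\pm(\langle\phi^n\rangle-n\langle\phi\rangle)$, so $\nu$ is homogeneous. By \eqref{eq:comm} it vanishes on $\pm(\langle\gamma^{-1}\phi\gamma\rangle-\langle\phi\rangle)$, so $\nu$ is $\Symp(M)$-invariant.

To estimate the defect we use a standard fact (see \cite{Bav}): for odd $m$, the element $\phi^m\psi^m(\phi\psi)^{-m}$ is a product of at most $m/2+3$ commutators. Indeed, the cyclic $m$-fold cover of a pair of pants in which both generators map to $1\in\Z/m$ has three boundary circles and genus $(m-1)/2$. So a product of conjugates of the three factors is a product of $(m-1)/2$ commutators, and each conjugation costs at most one more. By \eqref{eq:comm},
\[ N\big(\pm(\langle\phi\rangle+\langle\psi\rangle-\langle\phi\psi\rangle)\big)\le A, \]
and hence $D(\nu)\le A$.

Finally, $\nu(\phi)\le N(\langle\phi\rangle)\le\ell(\phi)$. This gives the bound for elementary pairs. It also gives $\nu(\phi_H)\le I(H)$ for $H\ge0$, so $\nu$ is stable by Lemma \ref{lem:criterion}.
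\end{proof}

\section{Annuli}\label{sec:annuli}

In this section we obtain the Calabi property. On a non-separating annulus we use the fact that a bump function generates a commutator of non-Hamiltonian maps. Commutators of this kind were used by Kawasaki and M. Kimura \cite{KK} to show that $\mu_{\rm Py}$ does not extend to the identity component of $\Symp(M)$. The other annuli are handled by a finite cover.

\begin{lem}\label{lem:nonsep}
Let $\nu$ be as in Proposition \ref{prop:dual}. If $H$ is supported in a compact annulus with non-separating core, then $\nu(\phi_H)=I(H)$.
\end{lem}

\begin{proof}
Enlarge the annulus to one with coordinates $(y,\theta)\in[0,L+\delta]\times\R/\Z$ and $\omega=dy\wedge d\theta$, so that $H$ is supported in $\{\delta\le y\le L\}$. Choose a point $p$ outside the enlarged annulus. Since the core does not separate, $d\theta$ extends to a closed form on $M$, which we may take to vanish near $p$. A suitable time map $\gamma$ of the corresponding symplectic flow satisfies $\gamma(y,\theta)=(y-L,\theta)$ for $L\le y\le L+\delta$.

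Let $u(y)\ge0$ be supported in $(0,\delta)$ with integral one, and let $\alpha=u(y)\,dy$. Then $\alpha-\gamma^*\alpha=dF$, where $F\ge0$ is supported in the enlarged annulus and equals $1$ on $\{\delta\le y\le L\}$. Let $f_T$ be the flow of the vector field $X$ with $i_X\omega=\alpha$. The forms $\alpha$ and $\gamma^*\alpha$ have disjoint supports, so $[f_T,\gamma]=\phi_{TF}$. Hence $(\phi_F^T,\,TI(F))$ is elementary of type (II), and
\[ T\nu(\phi_F)\le TI(F)+2A\qquad\text{for all }T\in\Z. \]
Thus $\zeta_\nu(F)=0$, and Lemma \ref{lem:basic}(iii) applies.
\end{proof}

\begin{lem}\label{lem:cover}
Let $q:M'\to M$ be the cover corresponding to the kernel of $\pi_1(M)\to H_1(M;\Z/2)$. If $c\subset M$ is a non-contractible simple closed curve, then every component of $q^{-1}(c)$ is non-separating.
\end{lem}

\begin{proof}
A simple closed curve which covers a non-separating curve is nonzero in real homology, so it is non-separating. This settles the case of non-separating $c$. If $c$ separates, both sides have positive genus. Choose a class in $H^1(M;\Z/2)$ which is nonzero on each side. In the associated double cover each side has connected preimage, and $c$ has two lifts, so neither lift separates. The map $q$ factors through this double cover.
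\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:exist}]
Let $n$ be the degree of $q$. The area of $(M',q^*\omega)$ is $nA=-\chi(M')$, as our normalization requires. Let $\nu'$ be given by Proposition \ref{prop:dual} for $M'$, and put
\[ \mu(\phi_H)=\frac1n\,\nu'(\phi_{H\circ q}). \]
Loops of diffeomorphisms of $M$ are contractible \cite{EE}, so they lift to loops, and $\phi_H\mapsto\phi_{H\circ q}$ is a well-defined homomorphism. Therefore $\mu$ is a quasi-morphism with $D(\mu)\le nA/n=A$. It is stable because $\zeta_\mu(H)=\zeta_{\nu'}(H\circ q)$. It is $\Symp(M)$-invariant because the cover is characteristic, so that every symplectomorphism lifts.

Let $H$ be supported in an annulus with non-contractible core. By Lemma \ref{lem:cover}, $H\circ q$ is a sum of Hamiltonians supported in disjoint non-separating annuli. Their time-one maps commute, so Lemma \ref{lem:nonsep} gives $\mu(\phi_H)=I(H\circ q)/n=I(H)$. Finally, an annulus with contractible core lies in a disc, and every disc lies in an annulus with non-contractible core.
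\end{proof}

\section{Pairs of Pants and the Defect}\label{sec:pants}

In this section $\nu$ is a stable quasi-morphism which is Calabi on annuli, and hence on discs. We write $\zeta=\zeta_\nu$. We first express $\zeta$ through weights attached to pairs of pants, in the spirit of \cite{Z1}. Then we use the lantern relation to bound each weight by the defect.

\begin{lem}\label{lem:modify}
Let $F,G\in C^\infty(M)$ agree outside a compact annulus $C$ and be locally constant near $\partial C$. Then $\zeta(F)=\zeta(G)$.
\end{lem}

\begin{proof}
Choose $F_0$ equal to $F$ outside $C$, such that $dF_0|_C$ is supported in a thin annulus near one boundary circle on which $F$ and $G$ are constant. Then $F_0$ Poisson commutes with $F$ and $G$, and both $F-F_0$ and $G-F_0$ are supported in $C$. So $\zeta(F)=\zeta(F_0)=\zeta(G)$.
\end{proof}

\begin{defn}
Let $P\subset M$ be a compact embedded pair of pants, and attach disjoint compact collars $C_1,C_2,C_3$ to it from the outside. A \textbf{plateau function} of $P$ is a smooth function $\psi:M\to[0,1]$ which equals $1$ near $P$ and is supported in the interior of $P\cup C_1\cup C_2\cup C_3$. The \textbf{weight} of $P$ is $\tau(P)=\zeta(\psi)$.
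\end{defn}

Any two plateau functions can be compared with a third one of smaller support by Lemma \ref{lem:modify}, so $\tau(P)$ is well defined. A plateau function of $P$ is also one for every nearby pair of pants. Hence $\tau(P)$ depends only on the isotopy class of $P$.

Let $F$ be a generic Morse function with essential critical points $x_1,\dots,x_A$ and critical values $c_i=F(x_i)$. For small $\epsilon$, the component $P_i$ of $F^{-1}[c_i-\epsilon,c_i+\epsilon]$ through $x_i$ is a pair of pants, and the complement of $\bigcup_i\Int P_i$ is a disjoint union of annuli \cite[Section 5]{R}. The isotopy class of $P_i$ does not depend on $\epsilon$.

\begin{lem}\label{lem:morse}
We have $\sum_i\tau(P_i)=1$ and $\zeta(F)=\sum_i\tau(P_i)F(x_i)$.
\end{lem}

\begin{proof}
Choose plateau functions $\psi_i$ of the $P_i$ with disjoint supports. Applying Lemma \ref{lem:modify} on each complementary annulus gives $1=\zeta(1)=\zeta(\sum\psi_i)=\sum\tau(P_i)$. Next, let $u:\R\to\R$ be smooth, equal to $c_i$ on $[c_i-2\epsilon,c_i+2\epsilon]$, and such that $|u(t)-t|\le3\epsilon$. In the same way,
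\[ \zeta(u\circ F)=\zeta\Big(\sum_i c_i\psi_i\Big)=\sum_i c_i\tau(P_i). \]
Let $\epsilon\to0$ and use Lemma \ref{lem:basic}(i).
\end{proof}

On an annulus with area form $dy\wedge d\theta$, $\theta\in\R/\Z$, the time-one map of a function $h(y)$ is $(y,\theta)\mapsto(y,\theta+h'(y))$. By a \textbf{twist} we mean a map $(y,\theta)\mapsto(y,\theta+v(y))$, where the smooth profile $v$ equals $1$ near the lower end of the annulus and $0$ near the upper end. This notion is unchanged by the substitution $(y,\theta)\mapsto(-y,-\theta)$, so all twists are Dehn twists of the same handedness. The inverse of a twist is given by the profile $1-v$.

\begin{prop}\label{prop:lantern}
For every pair of pants $P\subset M$ we have $A^2\tau(P)\le D(\nu)$.
\end{prop}

\begin{proof}
\emph{Step 1: the relation.} Let $Q$ be a sphere with four holes, with boundary circles $a_1,a_2,a_3,d$ and an area form $\omega_0$ of total area one. The lantern relation \cite[Section 5.1]{FM} gives, after a suitable numbering, curves $b_1,b_2,b_3$ such that $b_i$ separates $a_i\cup d$ from the other two boundary circles and
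\[ w=T_{b_1}T_{b_2}T_{b_3}T_{a_1}^{-1}T_{a_2}^{-1}T_{a_3}^{-1}T_d^{-1} \]
is isotopic to the identity with compact support in $\Int Q$. Here $T_{b_i}$ is a twist in an annulus about $b_i$. The maps $T_{a_i},T_d$ are twists in boundary collars, which are disjoint from each other and from these annuli.

By Moser's argument the isotopy can be taken area-preserving. Its flux lies in $H^1_c(\Int Q;\R)$, which is spanned by classes of forms $u(y)\,dy$ supported in the collars of the $a_i$. By changing the profiles of the $T_{a_i}$ we make this flux zero. Then $w$ is generated by a Hamiltonian $G$ with compact support in $\Int Q$. All these data are now fixed.

\emph{Step 2: a thin embedding.} Let $\delta>0$ be small. By Moser's theorem, after an isotopy of $P$ we may assume that $P=Q\cup\Delta$, where $\Delta$ is a disc bounded by $d$, that $\omega|_Q=\delta\omega_0$, and that $M\setminus P$ has area $\delta$. So $\Delta$ has area $A-2\delta$. Extend the twists to $M$ by the identity. Now $w$ is generated by $\delta G$, and Lemma \ref{lem:basic}(i) gives
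\[ \nu(w)=O(\delta). \]
Here and below the implied constants do not depend on $\delta$. Choose a plateau function $\psi$ of $P$, with the collar $C_i$ attached along $a_i$. Then
\[ \nu(\phi_\psi)=I(\psi)-A\tau(P)=A-A\tau(P)+O(\delta). \]

\emph{Step 3: four autonomous maps.} Identify the union of $\Delta$ and the collar of $d$ with a round disc, so that the invariant circles of $T_d$ are concentric. Let $y=\pi|z|^2$ on this disc. Then $T_d=\phi_{H_0}$, where $H_0=h_0(y)$ is supported in the disc, $h_0'=1$ on $\Delta$, and $h_0'$ is the profile of $T_d$ on the collar.

For $i=1,2,3$, let $Z_i\subset P$ be the annulus between $a_i$ and the far boundary of the annulus about $b_i$. It contains $\Delta$, so its area is $L_i=A+O(\delta)$. Choose coordinates $(y,\theta)\in[0,L_i]\times\R/\Z$ on $Z_i$, with $\omega=dy\wedge d\theta$ and $y=0$ on $a_i$, whose circles extend those used to define $T_{a_i}$ and $T_{b_i}$. Define $h_i(y)$ by $h_i(L_i)=0$ and the following rule: $h_i'$ is the profile of $T_{a_i}^{-1}$, going from $0$ to $1$, on the collar of $a_i$; it is the profile of $T_{b_i}$ on the annulus about $b_i$; and it is $1$ in between. Put $s_i=-h_i(0)$. Let $H_i$ equal $h_i(y)$ on $Z_i$, $-s_i\psi$ on $C_i$, and zero elsewhere. This is a smooth function supported in the annulus $Z_i\cup C_i$, and
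\[ \phi_{H_i}=T_{b_i}T_{a_i}^{-1}\sigma_i, \]
where $\sigma_i$ equals $\phi_\psi^{-s_i}$ on $C_i$ and the identity elsewhere.

For $0\le i\le3$, the derivative $h_i'$ is bounded and equals $1$ outside intervals of length $O(\delta)$. So $h_i(y)=y-A+O(\delta)$. In particular $s_i=A+O(\delta)$ for $i=1,2,3$, and the Calabi property gives
\[ \nu(\phi_{H_i})=I(H_i)=-\tfrac12A^2+O(\delta)\qquad(0\le i\le3). \]

\emph{Step 4: the estimate.} By the definition of $w$,
\[ \phi_{H_1}\phi_{H_2}\phi_{H_3}=w\,\phi_{H_0}\,\sigma_1\sigma_2\sigma_3 . \]
So $\sigma_1\sigma_2\sigma_3$ is generated by a Hamiltonian with compact support in the interior of $P\cup C_1\cup C_2\cup C_3$. Its flux through an arc joining the $i$-th and $j$-th boundary circles of this surface is $\pm(s_i-s_j)$, and it must vanish. Hence the $s_i$ have a common value $s$, and
\[ \phi_{H_1}\phi_{H_2}=w\cdot\phi_{H_0}\,\phi_\psi^{-s}\,\phi_{H_3}^{-1}. \]
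The last three factors have disjoint supports, so they commute. The factor $w$ has Hofer norm $O(\delta)$. By Lemma \ref{lem:basic},
\[ \nu(\phi_{H_1}\phi_{H_2})=\nu(\phi_{H_0})-s\,\nu(\phi_\psi)-\nu(\phi_{H_3})+O(\delta)=-A^2+A^2\tau(P)+O(\delta). \]
On the other hand, $\nu(\phi_{H_1})+\nu(\phi_{H_2})=-A^2+O(\delta)$. Thus $A^2\tau(P)\le D(\nu)+O(\delta)$, and we let $\delta\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rigid}]
Let $F$ be a generic Morse function. By Lemma \ref{lem:morse} and Proposition \ref{prop:lantern},
\[ 1=\sum_{i=1}^{A}\tau(P_i)\le\frac{D(\nu)}A . \]
If $D(\nu)=A$, every $\tau(P_i)$ must equal $1/A$. Lemma \ref{lem:morse} and \eqref{eq:py} then give $\zeta(F)=\xi(F)$. Both functionals are continuous in the uniform norm, so they agree on $C^\infty(M)$.
\end{proof}

\section{The Torus}\label{sec:torus}

Now let $M=\R^2/\Z^2$ with the standard area form. The vertical Euler class gives no information here. Instead, we lift Hamiltonians to the plane, cut them off in large discs, and regard these discs as punctured spheres. The boundary layer of a large Euclidean disc has negligible relative area, so the cutoff will cost only a bounded error.

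A \textbf{monotone link} in a sphere of area $(n+1)b$ is a union of $n$ disjoint embedded circles $L_1,\dots,L_n$ all of whose complementary components have area $b$. The following theorem is due to D. Cristofaro-Gardiner, V. Humili\`ere, C.~Y. Mak, S. Seyfaddini and I. Smith \cite[Theorems 7.6 and 7.7]{C1}. We use the formulation of \cite[Section 2.2.2]{C2}, with the area rescaled.

\begin{thm}\label{thm:link}
On a sphere of area $(n+1)b$ there is a quasi-morphism $r_n$ of defect at most $2(n+1)b/n$ with the following property. Put
\[ c_n(G)=\frac{I(G)}{(n+1)b}+r_n(\phi_G). \]
Then for every Hamiltonian $G$ and every monotone link with $n$ components,
\begin{equation}\label{eq:control}
\frac1n\sum_{i=1}^n\int_0^1\min_{L_i}G_t\,dt\le c_n(G)\le\frac1n\sum_{i=1}^n\int_0^1\max_{L_i}G_t\,dt .
\end{equation}
\end{thm}

Fix $0<b\le1$, so that these defects are at most $4$. Let $\Delta_n\subset\R^2$ be the open disc of area $(n+1)b$ about the origin. We identify it symplectically with the sphere minus a point.

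\begin{defn}
A sequence $G=(G_n)$ of Hamiltonians with compact support in $\Delta_n$ is \textbf{tame} if $G_n$ and each of its spatial derivatives are bounded independently of $n$. Two tame sequences are \textbf{equivalent} if, for some $R$ independent of $n$, they agree at all points at distance more than $R$ from $\partial\Delta_n$. Fix a nonprincipal ultrafilter on the positive integers, and let $c(G)$ be the limit of the bounded sequence $c_n(G_n)$ along it.
\end{defn}

Tame sequences are closed under $\#$, and $c$ is additive under $\#$ up to an error of $4$. The flows of a tame sequence move points by a bounded distance.

\begin{lem}\label{lem:local}
If $G$ is equivalent to zero, then $c(G)=0$. If $G$ and $G'$ are equivalent, then $|c(G)-c(G')|\le4$. If in addition both are autonomous, then $c(G)=c(G')$.
\end{lem}

\begin{proof}
The concentric circles enclosing the areas $b,2b,\dots,nb$ form a monotone link. Only $O(\sqrt n)$ of them lie within distance $R$ of $\partial\Delta_n$, so \eqref{eq:control} gives the first claim. For the second, write $G'=G\#K$ with $K_t=(G'_t-G_t)\circ\phi_G^t$, and note that $K$ is equivalent to zero. For autonomous sequences $c(mG)=mc(G)$, so the third claim follows from the second applied to $mG$ and $mG'$.
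\end{proof}

Choose a tame sequence of autonomous cutoffs $0\le\chi_n\le1$, with $\chi_n=1$ at distance at least $1$ from $\partial\Delta_n$. For a Hamiltonian $H$ on $M$, with lift $\widetilde H$ to $\R^2$, let $c(H)$ be the value of $c$ on the sequence $(\chi_n\widetilde H)$.

\begin{prop}\label{prop:torusqm}
There is a stable quasi-morphism $\mu_b$ on $\Ham(M)$ such that $\zeta_{\mu_b}(F)=c(F)$ for all $F\in C^\infty(M)$.
\end{prop}

\begin{proof}
The sequences $\chi_n\widetilde{H\#K}$ and $(\chi_n\widetilde H)\#(\chi_n\widetilde K)$ are equivalent. Hence
\begin{equation}\label{eq:torusqm}
|c(H\#K)-c(H)-c(K)|\le8 .
\end{equation}
By \eqref{eq:control} for the concentric link, $c(H)\ge0$ if $H\ge0$, and $c(H)=I(H)$ if $H$ depends only on $t$.

Call $H$ normalized if each $H_t$ has zero mean. We claim that $c(L)=0$ if $L$ is normalized and $\phi_L=\id$. The group $\Ham(M)$ is simply connected \cite[Section 7.2]{P}. So there is a smooth family of normalized Hamiltonians $L^r$ with $\phi_{L^r}=\id$, $L^0=0$ and $L^1=L$. For any smooth family of Hamiltonians $G^r$, variation of constants shows that the path $r\mapsto\phi_{G^r}$ is generated by
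\[ K_r=\int_0^1(\partial_rG^r_t)\circ\phi_{G^r}^t\circ\phi_{G^r}^{-1}\,dt, \]
and $I(K)=I(G^1)-I(G^0)$. For $G^r=L^r$ this Hamiltonian is normalized and generates a constant path, so it vanishes. For $G^r=\chi_n\widetilde L^r$ the same formula therefore gives a tame sequence equivalent to zero. Its $n$-th term has the same time-one map and the same integral as $\chi_n\widetilde L$, and hence the same value of $c_n$. The claim follows from Lemma \ref{lem:local}.

Two Hamiltonians with the same time-one map differ, in the sense of $\#$, by such an $L$ and a function of $t$. So $I(H)-c(H)$ depends only on $\phi_H$, up to a uniformly bounded error. Choosing one Hamiltonian for each element of $\Ham(M)$, we obtain from \eqref{eq:torusqm} a quasi-morphism, not necessarily homogeneous. Its homogenization $\mu_b$ satisfies
\[ |\mu_b(\phi_H)-I(H)+c(H)|\le C \]
for a constant $C$ and all $H$. It is stable by Lemma \ref{lem:criterion}. Applying the last inequality to $mF$ and letting $m\to\infty$ gives $\zeta_{\mu_b}(F)=c(F)$.
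\end{proof}

The proof of the second part of the next lemma adapts the use of equidistributed links in \cite{C1}.

\begin{lem}\label{lem:values}
\begin{enumerate}
\item[(i)] Let $F=f(\pi|z|^2)$ be supported in a symplectically embedded closed round disc in $M$, with $f$ extended by zero. Then $c(F)=b\sum_{j\ge1}f(jb)$.
\item[(ii)] Let $b=1$, and suppose that the lift of $F\in C^\infty(M)$ is constant on each line in some fixed direction. Then $c(F)=\int_MF\omega$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) There are $nb+O(\sqrt n)$ lifts of the disc contained in $\Delta_n$. Let $G_n$ be the sum of the corresponding copies of $F$. By Lemma \ref{lem:local}, $c(F)=c(G)$. The copies have disjoint supports, so $c_n$ is additive on them. In one lifted disc take the circles $\pi|z|^2=jb$, and complete them to a monotone link by nested circles outside that disc. By \eqref{eq:control}, this copy contributes $\frac1n\sum_{j\ge1}f(jb)$. Summing over the copies gives the formula.

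(ii) Fix $\epsilon>0$. Tile the plane by rectangles of length $(1+\epsilon)/\epsilon$ in the given direction and of width $(1+\epsilon)\epsilon$. The oscillation of $\widetilde F$ on each tile is $O(\epsilon)$. In each tile contained in $\{\chi_n=1\}$ choose a circle bounding a disc of area $1$. The number of these circles is $m=n/(1+\epsilon)^2+o(n)$, which is less than $n$ for large $n$. The complement of their discs in the sphere is connected and has area $n+1-m$. We add $n-m$ nested circles in it to obtain a monotone link. By \eqref{eq:control},
\[ c_n(\chi_n\widetilde F)=\frac1n\int_{\Delta_n}\widetilde F\,\omega+O(\epsilon)+o(1)=\int_MF\omega+O(\epsilon)+o(1). \]
Let $n\to\infty$ and then $\epsilon\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:torus}]
Round discs of every area less than $1$ embed in $M$. For $f$ supported in $(0,1)$ and $F$ as in Lemma \ref{lem:values}(i), we have
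\[ \mu_b(\phi_F)=\int_0^1f(y)\,dy-b\sum_{j\ge1}f(jb). \]
The signed measures on $(0,1)$ defined by the right-hand side are linearly independent. Indeed, in a nontrivial combination consider the least $b$ which occurs. If $b<1$, the combination has an atom at $b$. If $b=1$, it is a nonzero multiple of Lebesgue measure. Hence the $\mu_b$ are linearly independent.

From now on let $b=1$ and $\zeta=\zeta_{\mu_1}$. Every closed embedded disc in $M$ has area less than $1$, so $\zeta$ vanishes on the functions in Lemma \ref{lem:values}(i). Applying Lemma \ref{lem:basic}(iii) with a radial function on a slightly larger disc, we see that $\mu_1$ is Calabi on discs.

Let $F$ be a generic Morse function. Choose a smooth $u:\R\to\R$, uniformly close to the identity and constant near each critical value of $F$. The part of $M$ lying over a tree of the Reeb graph, with the root removed, is an open disc. Thus $u\circ F-u\circ\widehat F$ is a sum of smooth functions with compact support in disjoint open discs. These functions and $u\circ\widehat F$ are locally functions of $F$, so they Poisson commute. Therefore $\zeta(u\circ F)=\zeta(u\circ\widehat F)$.

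The regular level circles over the loop of the Reeb graph are non-separating, hence parallel. Choose such circles on both sides of each root, close to it. They cut $M$ into annuli, and on each annulus either $u\circ\widehat F$ is constant, or $\widehat F=F$ has no critical points. So $u\circ\widehat F$ is constant on the fibers of a fibration of $M$ by circles. Action-angle coordinates give a symplectomorphism which takes this fibration to the horizontal one. Every symplectomorphism of the torus is the composition of a Hamiltonian diffeomorphism and an affine map. Hence some Hamiltonian diffeomorphism takes the fibration to a linear one. By Lemma \ref{lem:basic}(ii) and Lemma \ref{lem:values}(ii),
\[ \zeta(u\circ F)=\zeta(u\circ\widehat F)=\int_M(u\circ\widehat F)\,\omega . \]
Letting $u$ tend to the identity and using \eqref{eq:pytorus}, we obtain $\zeta(F)=\xi(F)$. By continuity this holds for all smooth $F$.
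\end{proof}

\end{document}
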